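\documentclass[12pt]{article}

\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\inv}{^{-1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thmi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{qu}[thm]{Question}

\title{Unitary groups of II$_1$ factors have only tensor representations}
\author{Claude}
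\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every unitary representation of the unitary group of a II$_1$ factor on a separable Hilbert space is continuous, and we classify all the continuous unitary representations of these groups. This is an analogue of the Kirillov--Olshanski theorem for arbitrary II$_1$ factors.
\end{abstract}

\section{Introduction}

Factoring elements into involutions is an effective way to make the algebraic structure of a large group control its topology. It underlies the automatic continuity theorem of Kittrell and Tsankov for full groups \cite{KT}, and the proof by Dowerk and Le Ma\^itre that derived $\mathrm L^1$ full groups of hyperfinite ergodic graphings have topological bounded normal generation \cite{DLM}. The latter follows a simple scheme. One captures a single involution with small support, reaches by conjugation the involutions whose support has the same size, and recovers general elements by cutting supports into invariant pieces and multiplying. Here we apply products of involutions to a problem in representation theory.

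For the unitary group of $\ell^2$, two theorems give a complete picture. Kirillov and Olshanski showed that its strongly continuous unitary representations are direct sums of subrepresentations of the tensor representations $u\mapsto u^{\otimes k}\otimes\bar u^{\otimes l}$ \cite{Kir,Ols}. Tsankov showed that all its homomorphisms to separable groups are continuous \cite{Tsa}. So every representation of the abstract group on a separable Hilbert space is known.

The same problem for the unitary group $\U(M)$ of a II$_1$ factor $M$ has, to our knowledge, only received partial answers. Dowerk and Thom proved that homomorphisms from the projective unitary group of a separable II$_1$ factor to separable SIN groups are continuous \cite{DT}, and Enomoto and Izumi classified the characters of $\U(M)$ \cite{EI}. These results apply to representations that generate a finite von Neumann algebra, which already excludes the conjugation action on $\mathrm L^2(M)$. Particular tensor representations were decomposed by Belti\c t\u a and Neeb \cite{BN} and by Nessonov \cite{Nes}. For the related unit groups of non-discrete irreducible continuous rings, Schneider and Thom recently showed that there is no nontrivial separable unitary representation at all \cite{ST}, using the automatic continuity theorem of Bernard and Schneider \cite{BS}.

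We solve the problem for all II$_1$ factors. The group $\U(M)$ carries the strong operator topology, and continuity of a representation means strong continuity.

\begin{thmi}[{see Cor.~\ref{cor: AC}}]\label{thm: intro AC}
Let $M$ be a II$_1$ factor. Every unitary representation of the abstract group $\U(M)$ on a separable Hilbert space is continuous.
\end{thmi}

To describe these representations, let $k,l\geq0$ and let $S=S_k\times S_l\leq S_{k+l}$. A \textbf{$(k,l)$-module} over $M$ is a Hilbert space $\cM$ endowed with
\begin{itemize}
\item normal unital $*$-representations $\rho_1,\dots,\rho_k$ and normal unital $*$-antirepresentations $\rho_{k+1},\dots,\rho_{k+l}$ of $M$, whose ranges commute pairwise;
\item a unitary representation $V$ of $S$ such that $V_s\rho_a(x)V_s^*=\rho_{s(a)}(x)$.
\end{itemize}
It carries the \textbf{tensor representation}
$$u\longmapsto\rho_1(u)\cdots\rho_k(u)\,\rho_{k+1}(u^*)\cdots\rho_{k+l}(u^*)$$
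of $\U(M)$. Let $\cM^\circ$ be the closed span of the $S$-invariant vectors $\xi$ for which there is a projection $p\in M$ with $\rho_a(p)\xi=\xi$ for $a\leq k$ and $\rho_a(p)\xi=0$ for $a>k$. This subspace is invariant, and we write $\pi_\cM$ for the subrepresentation it defines. For instance, $(1,1)$-modules are Connes' correspondences, and $\pi_{\mathrm L^2(M)}$ is the conjugation action on $\mathrm L^2(M)\ominus\C1$.

\begin{thmi}[{see Thm.~\ref{thm: main}}]\label{thm: intro classification}
Let $M$ be a II$_1$ factor. Every continuous unitary representation of $\U(M)$ is equivalent to
$$\bigoplus_{k,l\geq0}\pi_{\cM_{k,l}},$$
where the $(k,l)$-modules $\cM_{k,l}$ are unique up to isomorphism. Moreover, $\pi_\cM$ is irreducible if and only if $\cM$ is.
\end{thmi}

No amenability assumption is made on $M$. For homomorphisms to general separable groups we only obtain the weaker Theorem \ref{thm: tame}.

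An argument with involutions, similar to the scheme of \cite{DLM}, gives continuity on elements of small support, which is the only information we have at the start. Cutting along invariant pieces then gives continuity of the representations of finite degree. Finally, the same cutting shows that a certain energy, which plays the part of the number operator, is invariant under a large corner of $\U(M)$. The use of vectors fixed by a corner comes from \cite{Ols}.

Section \ref{sec: prelim} introduces supports, weights and the degree of a representation. In Section \ref{sec: invol} we use products of involutions to prove a first automatic continuity result. Section \ref{sec: recon} reconstructs a representation of finite degree from a single weight space. In Section \ref{sec: energy} we show that there are enough subrepresentations of finite degree, and deduce Theorems \ref{thm: intro AC} and \ref{thm: intro classification}.

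\section{Preliminaries}\label{sec: prelim}

\subsection{Supports and involutions}

Let $M$ be a II$_1$ factor with trace $\tau$, and put $G=\U(M)$. The topology of $G$ is induced by the norm $\norm{\cdot}_2$. A \textbf{partition} of a projection $p$ is a finite family of orthogonal projections with sum $p$.

We use the following standard facts freely. Two partitions of $1$ with the same list of traces are conjugate. Maximal abelian subalgebras are diffuse, so every partition of $1$ can be conjugated into any one of them. A partition of $1$ into $n$ projections of equal trace is the diagonal $(e_{aa})$ of a decomposition $M=M_n(\C)\otimes N$, where $N$ is a II$_1$ factor. All unital copies of $M_n(\C)$ are conjugate.

\begin{df}
The \textbf{support} $\supp u$ of $u\in G$ is the range projection of $u-1$, and we put $\rk u=\tau(\supp u)$. For a projection $p$, the \textbf{corner} $G_p\cong\U(pMp)$ is the group of all $u\in G$ with $\supp u\leq p$.
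\end{df}

Any $u\in G_p$ can be \textbf{cut} into pieces of arbitrarily small support: if $(p_i)$ is a fine partition of $p$ in a maximal abelian subalgebra containing $u$ and $p$, then $u=\prod_i(up_i+1-p_i)$. We also need the following quantitative form of a theorem of Broise \cite{Bro}.

\begin{thm}[{\cite[Section 3]{DT}}]\label{thm: Broise}
Every unitary of a II$_1$ factor is a product of $32$ involutions of trace zero.
\end{thm}

\subsection{Tame representations and their degree}

From now on, representations are unitary but are not assumed to be continuous.

\begin{df}
A representation $\pi$ of $G$ on $\cH$ is \textbf{tame} if
\begin{enumerate}[(T1)]
\item $\pi(u)\to1$ strongly as $\rk u\to0$;
\item $\pi$ is continuous on $\U(B)$ for every finite-dimensional unital $*$-subalgebra $B\subseteq M$.
\end{enumerate}
We write $\cH^e$ for the space of $G_e$-fixed vectors.
\end{df}

Continuous representations are tame, since $\norm{u-1}_2\leq2(\rk u)^{1/2}$. Tameness passes to subrepresentations and to restrictions to corners.

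Let $\pi$ be tame and let $(p_1,\dots,p_r)$ be a partition of $1$. By (T2), $\cH$ is the direct sum of the \textbf{weight spaces} $\cH_\nu$, $\nu\in\Z^r$, on which $\sum z_ap_a$ acts by $\prod z_a^{\nu_a}$. We call $\nu$ a weight if $\cH_\nu\neq0$, and its \textbf{length} is $|\nu|=\sum|\nu_a|$. If the partition is refined, then $\nu$ is obtained by adding up entries of a weight of the finer partition, whose length is at least $|\nu|$.

\begin{df}
The \textbf{degree} of $\pi$ is the supremum of the lengths of all weights of all partitions of $1$. We say that $\pi$ is \textbf{pure of type} $(k,l)$ if scalars $z$ act by $z^{k-l}$ and every nonzero subrepresentation has degree exactly $k+l$.
\end{df}

The vectors orthogonal to all weight spaces of length greater than $D$ form the largest subrepresentation $\cH_{\leq D}$ of degree at most $D$. Decomposing each $\cH_{\leq D}\ominus\cH_{\leq D-1}$ under the scalars, we see that the closure of $\bigcup_D\cH_{\leq D}$ is in a unique way a direct sum of pure representations, one of each type.

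Finally, let $x$ belong to a finite-dimensional unital $*$-subalgebra $B$. The complexified derivative $d\pi(x)$ is a bounded operator on each isotypic component of $\U(B)$. We write $d\pi(x)$ for the direct sum of these operators, which is closed, and we put $\norm{d\pi(x)\eta}=\infty$ outside its domain. Thus
\begin{equation}\label{eq: isotypic}
\norm{d\pi(x)\eta}^2=\sum_\lambda\norm{d\pi(x)\eta_\lambda}^2,
\end{equation}
where the $\eta_\lambda$ are the isotypic components of $\eta$. This quantity does not depend on $B$, because the isotypic projections of $\U(B)$ commute with those of a subgroup.

\section{Products of involutions and automatic tameness}\label{sec: invol}

We work in the framework of Rosendal and Solecki \cite{RS}. Fix a symmetric set $W\subseteq G$ containing $1$, and elements $g_k$ such that $G=\bigcup_{k\geq1}g_kW$. Some $g_kW$ contains uncountably many elements of any given uncountable subgroup, so every uncountable subgroup meets $W^2$ in an uncountable set.

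The diagonal arguments in the next two lemmas are adapted from \cite{KT}.

\begin{lem}\label{lem: diagonal}
Let $H_1,H_2,\dots$ be pairwise commuting subgroups of $G$ and let $1\in Y_k\subseteq H_k$. Suppose that $\prod_ky_k$ converges in $G$ whenever $y_k\in Y_k$ for all $k$. Then there is $k$ such that $yvy\inv\in W^6$ for all $y\in Y_k$ and all $v\in H_k\cap W^2$.
\end{lem}
\begin{proof}
There is $k$ such that every $y\in Y_k$ is the $k$-th term of a sequence in $\prod_jY_j$ whose product lies in $g_kW$. Otherwise, choosing a counterexample $y_k$ for each $k$ would give a product lying in no $g_kW$.

Let $x,x'\in g_kW$ be such products, with $k$-th terms $y$ and $1$. Then $x'^{-1}x\in W^2$, and it acts on $H_k$ by conjugation in the same way as $y$.
\end{proof}

\begin{lem}\label{lem: small support}
There is $\delta>0$ such that $W^{194}$ contains every $u\in G$ with $\rk u\leq\delta$.
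\end{lem}
\begin{proof}
Take nonzero orthogonal projections $p_k$, and let $k$ be given by Lemma \ref{lem: diagonal} for $H_k=Y_k=G_{p_k}$. Choose $p\leq p_k$ of trace $\tau(p_k)/2$. The self-adjoint unitaries of a maximal abelian subalgebra of $pMp$ form an uncountable group, so $W^2\cap G_p$ contains an involution $s\neq1$.

Every involution of $G_{p_k}$ whose support has trace $\rk s$ is conjugate to $s$ in $G_{p_k}$, hence lies in $W^6$. Choose $q\leq p_k$ of trace $2\rk s$. Theorem \ref{thm: Broise} applied to $qMq$ gives $G_q\subseteq W^{192}$.

If the lemma fails, there are $u_j\notin W^{194}$ with $\rk u_j\leq2^{-j}\tau(q)$. The projection $f=\bigvee_j\supp(g_ju_jg_j\inv)$ has trace at most $\tau(q)$, so $v\inv fv\leq q$ for some $v\in G$. Write $v=g_jw$ with $w\in W$. Then $w\inv u_jw=v\inv g_ju_jg_j\inv v\in G_q$, so $u_j\in W^{194}$, a contradiction.
\end{proof}

We now run the diagonal argument along commuting matrix algebras. This was suggested by the work of Ber, Kudaybergenov and Sukochev on derivations \cite{BKS}, and the step in $\SU(2)$ is van der Waerden's \cite{vdW}.

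\begin{lem}\label{lem: scalars}
The set $W^{242}$ contains all scalar unitaries close enough to $1$.
\end{lem}
\begin{proof}
Fix an even $m\geq4$ with $1/m\leq\delta$, and pairwise commuting unital copies $B_1,B_2,\dots$ of $M_m(\C)$ in $M$. Apply Lemma \ref{lem: diagonal} to $H_k=\U(B_k)$ and $Y_k=\{y\in H_k:\norm{y-1}<2^{-k}\}$, and identify the resulting $H_k$ with $\U(m)$. There is $z\neq\pm1$ such that $v=\diag(z,\bar z,\dots,z,\bar z)\in W^2$.

Let $L\cong\SU(2)^{m/2}$ be the block diagonal group for the pairs $\{1,2\},\dots,\{m-1,m\}$. The set $C=\{yvy\inv:y\in Y_k\cap L\}\subseteq W^6$ is open in the $L$-conjugacy class of $v$. In $\SU(2)$, the multiplication map on the square of a noncentral conjugacy class is a submersion at every noncommuting pair, and these pairs are dense. So $C^2$ has nonempty interior in $L$, and $W^{24}$ contains a neighbourhood of $1$ in $L$. The same holds for the group $L'$ defined by the pairs $\{2,3\},\dots,\{m,1\}$.

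The product of the diagonal tori of $L$ and $L'$ maps onto the diagonal torus of $\SU(m)$, and this map is open. So $W^{48}$ contains a neighbourhood of $1$ in that torus. For a scalar $\omega$ close to $1$, Lemma \ref{lem: small support} now gives
$$\omega=\diag(\omega,\dots,\omega,\omega^{1-m})\,\diag(1,\dots,1,\omega^m)\in W^{48}W^{194}.\qedhere$$
\end{proof}

\begin{thm}\label{thm: tame}
Let $\varphi$ be a homomorphism from $G$ to a separable topological group. Then $\varphi(u)\to1$ as $\rk u\to0$, and $\varphi$ is continuous on $\U(B)$ for every finite-dimensional unital $*$-subalgebra $B$. In particular, every representation of $G$ on a separable Hilbert space is tame.
\end{thm}
\begin{proof}
Given a neighbourhood $O$ of $1$, choose a symmetric one $O'$ with $O'^{484}\subseteq O$. By separability, countably many left translates of $W=\varphi\inv(O'^2)$ cover $G$. Lemmas \ref{lem: small support} and \ref{lem: scalars} give the first assertion and the continuity of $\varphi$ on scalars.

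Applying this to corners, we see that $t\mapsto\varphi(e^{itp})$ is continuous for every projection $p$. The self-adjoint part of $B$ has a basis of projections $p_1,\dots,p_r$, and $(t_j)\mapsto e^{it_1p_1}\cdots e^{it_rp_r}$ is a chart of $\U(B)$ around $1$. So $\varphi$ is continuous on $\U(B)$.
\end{proof}

\section{Reconstruction of representations of finite degree}\label{sec: recon}

\begin{lem}\label{lem: continuous}
Let $\pi$ be a tame representation of finite degree. Then $\pi$ is continuous. Moreover, there is a bounded linear $*$-preserving Lie homomorphism $d\pi:M\to\mathrm B(\cH)$ such that $\pi(e^{ih})=e^{id\pi(h)}$ for all self-adjoint $h$. On bounded sets of self-adjoint elements, $d\pi$ is continuous from $\norm{\cdot}_2$ to the strong topology.
\end{lem}
\begin{proof}
Let $D$ be the degree. For self-adjoint $h$ with finite spectrum, the weight decomposition gives
\begin{equation}\label{eq: Lipschitz}
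\norm{\pi(e^{ih})-1}\leq D\norm h.
\end{equation}

We first treat unitaries $\diag(e^{ih},e^{-ih})\in M_2(\C)\otimes N=M$ with $\norm h\leq t\leq1$. In $\SU(2)$, for $|\theta|\leq t$ the matrix $\diag(e^{i\theta},e^{-i\theta})$ is a product $e^{it\sigma}e^{it\sigma'}$, where $\sigma,\sigma'$ are involutions of trace zero which can be chosen as Borel functions of $\theta$. By functional calculus, $\diag(e^{ih},e^{-ih})=e^{it\sigma}e^{it\sigma'}$ for two involutions $\sigma,\sigma'\in M$. By \eqref{eq: Lipschitz}, its image under $\pi$ is within $2Dt$ of $1$.

Now fix a unit vector $\xi$ and $\varepsilon>0$. By (T1), choose an even $n$ such that unitaries with $\rk\leq1/n$ move $\xi$ by at most $\varepsilon$. Let $\norm{u-1}\leq\eta\leq1/(2n)$, and cut $u$ as $\diag(u_1,\dots,u_n)$ in a suitable decomposition $M=M_n(\C)\otimes N$. Put $w_0=1$, and put $w_j=u_jw_{j-1}$ for odd $j$ and $w_j=w_{j-1}u_j$ for even $j$. Then $\norm{w_j-1}\leq n\eta$ and
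\begin{multline*}
u=\diag(w_1,w_1^*,\dots,w_{n-1},w_{n-1}^*)\\
\cdot\diag(1,w_2,w_2^*,\dots,w_{n-2},w_{n-2}^*,1)\cdot\diag(1,\dots,1,w_n).
\end{multline*}
After reordering the blocks, the first two factors are of the form just treated, with $t=2n\eta$. Hence $\norm{\pi(u)\xi-\xi}\leq8Dn\eta+\varepsilon$. By spectral calculus, any $u\in G$ is a product $u'u''$ with $\norm{u'-1}\leq\eta$ and $\rk u''\leq\norm{u-1}_2^2/\eta^2$. So $\pi$ is continuous.

It follows that \eqref{eq: Lipschitz} holds for all self-adjoint $h$. Thus $\pi$ is a norm continuous homomorphism of Banach--Lie groups, and we let $d\pi$ be its complexified derivative. The last assertion follows by writing $it\,d\pi(h)=\log\pi(e^{ith})$ for small $t$.
\end{proof}

Fix $k,l\geq0$, put $D=k+l$, and fix a decomposition $M=M_n(\C)\otimes N$ with $n>2D$. Let $I=\{1,\dots,k\}$ and $J=\{k+1,\dots,D\}$. Let $\mu\in\Z^n$ be equal to $1$ on $I$, to $-1$ on $J$ and to $0$ elsewhere. Unless stated otherwise, weights refer to the partition $(e_{aa})$. We view $S=S_k\times S_l$ as a group of permutation matrices.

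The next two lemmas are a version of the highest weight method; see \cite{JN} for its use with other bounded representations.

\begin{lem}\label{lem: weight space}
Let $\pi$ be tame and pure of type $(k,l)$.
\begin{enumerate}[(i)]
\item If $|\nu|=D$ and $\nu_b\leq0\leq\nu_a$, then $d\pi(e_{ab}\otimes x)\cH_\nu=0$ for all $x\in N$. In particular, $\cH_\mu$ is fixed by $G_e$ for $e=\sum_{a>D}e_{aa}$.
\item The maps $\rho_a(x)=\mu_a\,d\pi(e_{aa}\otimes x)$ for $a\leq D$, together with $V_s=\pi(s)$, turn $\cH_\mu$ into a $(k,l)$-module over $N$.
\item The space $\cH_\mu$ generates $\pi$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $|\nu|=D$, let $p\in N$ be a projection, and let $j$ be an eigenvalue of $d\pi(e_{aa}\otimes p)$ on $\cH_\nu$. Splitting $e_{aa}$ along $p$ gives a weight of length $D-|\nu_a|+|j|+|\nu_a-j|$. This is at most $D$, so $j$ lies between $0$ and $\nu_a$.

(i) If $a=b$, then $\nu_a=0$. The claim follows from this observation, since projections span a norm dense subspace of $N$. If $a\neq b$, the operator maps $\cH_\nu$ to a weight space of length $D+2$, which is zero.

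(ii) By the observation, the unital linear map $\rho_a$ sends projections to projections, and hence orthogonal projections to orthogonal projections. So $\rho_a(h^2)=\rho_a(h)^2$ for self-adjoint $h$ with finite spectrum, and then for all self-adjoint $h$. Thus $\rho_a$ is a Jordan homomorphism. As $\mu_a\rho_a$ is a Lie homomorphism, $\rho_a$ is multiplicative for $a\in I$ and antimultiplicative for $a\in J$. It is normal by Lemma \ref{lem: continuous}, and the commutation relations are immediate.

(iii) It suffices to show that $\mu$ is a weight of every nonzero subrepresentation. Such a subrepresentation has a weight of length $D$ for some partition. Weight projections are integrals over the torus, so by continuity this weight persists when the partition is slightly perturbed in $\norm{\cdot}_2$. We may therefore assume that all traces lie in $\frac1m\Z$ for a multiple $m$ of $n$. After refining and conjugating, we get a weight $\nu$ of length $D$ for the diagonal of a matrix algebra $M_n(\C)\otimes M_{m/n}(\C)\subseteq M$.

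Some entry $\nu_b$ is zero. If $|\nu_a|\geq2$, then moving one unit from $a$ to $b$ gives another weight of $\U(m)$, as root strings are unbroken. So we may assume that all entries lie in $\{0,\pm1\}$. Their sum is $k-l$, so there are $k$ entries $1$ and $l$ entries $-1$. A suitable permutation of $\nu$ restricts to $\mu$.
\end{proof}

\begin{lem}\label{lem: reconstruction}
Let $\pi$ and $\pi'$ be tame and pure of type $(k,l)$. Every isomorphism of $(k,l)$-modules $T:\cH_\mu\to\cH'_\mu$ extends uniquely to a unitary equivalence between $\pi$ and $\pi'$.
\end{lem}
\begin{proof}
Let $\Gamma$ be the group of block monomial unitaries of $M_n(\C)\otimes N$ whose underlying permutation preserves $I$ and $J$. It is generated by $S$, by the diagonal unitaries, and by elements of the corner $G_e$ of Lemma \ref{lem: weight space}(i). On $\cH_\mu$, the unitary $\diag(u_a)$ acts by $\prod_{a\in I}\rho_a(u_a)\prod_{a\in J}\rho_a(u_a^*)$. So $T$ intertwines the actions of $\Gamma$.

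Put $I'=I+D$ and $J'=J+D$. Let $w$ be the permutation matrix exchanging $a$ and $a+D$ for all $a\leq D$, and let $\mu'=w\mu$. Write $P_\nu$ for the projection onto $\cH_\nu$. We decompose $M=\mathfrak l\oplus\mathfrak m\oplus\mathfrak r$ by distributing the blocks $e_{ab}\otimes N$ as follows:
\begin{itemize}
\item $\mathfrak r$ receives those with $a\notin J$ and $b\notin I$;
\item $\mathfrak m$ receives those with $(a,b)\in(I'\times I)\cup(J\times J')$;
\item $\mathfrak l$ receives the others, all of which satisfy $a\notin I'$ and $b\notin J'$.
\end{itemize}
By Lemma \ref{lem: weight space}(i) and its adjoint, $d\pi(\mathfrak r)P_\mu=0$ and $P_{\mu'}d\pi(\mathfrak l)=0$.

Choose a linear basis of $M$ made of elements $e_{ab}\otimes x$ with $x$ unitary, ordered so that $\mathfrak l<\mathfrak m<\mathfrak r$. Ordered monomials span the enveloping algebra of the Lie algebra $M$. For such a monomial $X$, the operator $P_{\mu'}d\pi(X)P_\mu$ vanishes unless all factors of $X$ lie in $\mathfrak m$. By comparing weights, it also vanishes unless each index of $I\cup J\cup I'\cup J'$ occurs exactly once.

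In the remaining case, apply the factors of $X$ one at a time to a vector of $\cH_\mu$. Each factor $y=e_{ab}\otimes x$ meets a vector of weight $\nu$, where $|\nu|=D$ and $(\nu_b,\nu_a)$ is $(1,0)$ or $(0,-1)$. This vector is killed by $d\pi(y^*)$. It is therefore a highest weight vector of the standard representation, or of its dual, for the copy of $\U(2)$ determined by $y$. So $d\pi(y)$ acts on it as $\pm\pi(y+y^*+1-e_{aa}-e_{bb})$, with the sign $-$ in the dual case. Altogether,
$$P_\mu\pi(w)d\pi(X)P_\mu=(-1)^l\pi(\gamma_X)P_\mu,$$
where $\gamma_X\in\Gamma$ depends only on $X$.

Hence $T$ intertwines the compressions of $\pi(w)d\pi(X)$ and $\pi'(w)d\pi'(X)$ for every $X$ in the enveloping algebra. Any $u\in G$ can be written as $we^{ih}$. Expanding the exponential, we get $\langle\pi'(u)T\xi,T\eta\rangle=\langle\pi(u)\xi,\eta\rangle$ for all $\xi,\eta\in\cH_\mu$. We conclude by Lemma \ref{lem: weight space}(iii).
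\end{proof}

\begin{thm}\label{thm: pure}
For every $(k,l)$-module $\cM$ over $M$, the representation $\pi_\cM$ is continuous and pure of type $(k,l)$. Every tame pure representation of type $(k,l)$ is equivalent to some $\pi_\cM$, and $\cM$ is unique up to isomorphism. Moreover, $\pi_\cM$ is irreducible if and only if $\cM$ is.
\end{thm}
\begin{proof}
The tensor representation is continuous, has degree at most $D$, and scalars act by $z^{k-l}$. The space $\cM^\circ$ is spanned by vectors of weight $(k,-l)$ for partitions $(p,1-p)$. So it is orthogonal to $\cM_{\leq D-1}$, and $\pi_\cM$ is pure.

Let $\cV=(\C^n)^{\otimes D}$, where $M_n(\C)$ acts on the $a$-th factor directly if $a\in I$ and by transposition if $a\in J$, and where $S$ permutes the factors. The algebras $\rho_a(M_n(\C)\otimes1)$ generate a copy of $\mathrm B(\cV)$. Therefore $\cM=\cV\otimes\cK$ for a $(k,l)$-module $\cK$ over $N$, with $S$ acting diagonally. Every $\cK$ arises in this way, and isomorphisms of modules over $M$ correspond bijectively to isomorphisms of modules over $N$.

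Let $(\epsilon_a)$ be the standard basis of $\C^n$. The $S$-invariant vectors of weight $\mu$ in $\cM$ all lie in $\cM^\circ$, as one sees by taking $p=\sum_{a\in I}e_{aa}$. They form the range of the isometry
$$\Phi:\cK\to\cM,\qquad\Phi\kappa=|S|^{-1/2}\sum_{s\in S}\epsilon_{s(1)}\otimes\dots\otimes\epsilon_{s(D)}\otimes V_s^*\kappa.$$
Reindexing the sum gives $\pi_\cM(t)\Phi=\Phi V_t$ for $t\in S$. From $\rho_a(x)V_s^*=V_s^*\rho_{s(a)}(x)$ we get
$$\pi_\cM(\diag(u_a))\,\Phi=\Phi\prod_{a\in I}\rho_a(u_a)\prod_{a\in J}\rho_a(u_a^*).$$
So the module that Lemma \ref{lem: weight space} attaches to $\pi_\cM$ is isomorphic to $\cK$.

Given a tame pure $\pi$, take $\cK=\cH_\mu$. Lemma \ref{lem: reconstruction} gives $\pi\cong\pi_{\cV\otimes\cK}$. Conversely, unitary equivalences restrict to isomorphisms of the modules $\cH_\mu$, which proves uniqueness. The same lemma identifies the unitary groups of the commutants of $\pi_\cM$ and of $\cM$, which proves the last assertion.
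\end{proof}

\section{Finite degree for tame representations}\label{sec: energy}

Let $\pi$ be tame and let $e$ be a nonzero projection. Call a projection $p$ \textbf{$e$-small} if $p\leq1-e$ and $\tau(p)\leq\tau(e)$. For such a $p$, choose a partial isometry $x$ with $xx^*=p$ and $x^*x\leq e$. For $\eta\in\cH^e$, put
$$q(p,\eta)=\norm{d\pi(x)\eta}^2+\norm{d\pi(x^*)\eta}^2\in[0,\infty].$$
Any two choices of $x$ are conjugate under $G_e$, so this does not depend on $x$. The group $G_{1-e}$ preserves $\cH^e$, and
\begin{equation}\label{eq: covariance}
q(upu^*,\pi(u)\eta)=q(p,\eta)\qquad\text{for all }u\in G_{1-e}.
\end{equation}

\begin{lem}\label{lem: additive}
Let $\eta\in\cH^e$ and let $p$ be $e$-small.
\begin{enumerate}[(i)]
\item If $(p_1,p_2)$ is a partition of $p$, then $q(p,\eta)=q(p_1,\eta)+q(p_2,\eta)$.
\item If $\pi(e^{itp})\eta=e^{ijt}\eta$ for all $t$, then $q(p,\eta)\geq|j|\norm\eta^2$.
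\end{enumerate}
\end{lem}
\begin{proof}
(i) Write $x=x_1+x_2$ with $x_i=p_ix$. These two elements generate a finite-dimensional $*$-algebra. Let $\eta_\lambda$ be an isotypic component of $\eta$ for its unitary group. Since $\eta\in\cH^e$, the operator $d\pi(x_1^*x_1)$ kills $\eta_\lambda$. So $d\pi(x_1)\eta_\lambda$ and $d\pi(x_2)\eta_\lambda$ lie in its eigenspaces for the eigenvalues $-1$ and $0$, and are orthogonal. The same holds for $x_1^*$ and $x_2^*$, with eigenvalues $1$ and $0$. We conclude by \eqref{eq: isotypic}.

(ii) On each isotypic component for the algebra generated by $x$, we have
$$\norm{d\pi(x^*)\eta_\lambda}^2-\norm{d\pi(x)\eta_\lambda}^2=\langle d\pi(xx^*-x^*x)\eta_\lambda,\eta_\lambda\rangle=j\norm{\eta_\lambda}^2.\qedhere$$
\end{proof}

\begin{df}
The \textbf{energy} of $\eta\in\cH^e$ is $Q_e(\eta)=\sum_iq(p_i,\eta)$, where $(p_i)$ is a partition of $1-e$ into $e$-small projections.
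\end{df}

\begin{lem}\label{lem: invariant}
The energy does not depend on the partition, and it is invariant under $G_{1-e}$. If $0\neq e'\leq e$ and $\eta\in\cH^e$, then $Q_{e'}(\eta)=Q_e(\eta)$.
\end{lem}
\begin{proof}
Define $Q_e$ using a fixed partition $(p_1,\dots,p_r)$. By cutting, it suffices to prove invariance under those $u\in G_{1-e}$ whose support $s$ has trace at most $\tau(e)/r$. Let $p_i'\leq p_i$ be the range projection of $p_is$, and let $p'=\sum p_i'$. Then $s\leq p'$ and $p'$ is $e$-small. By Lemma \ref{lem: additive}(i),
$$Q_e(\eta)=q(p',\eta)+\sum_iq(p_i-p_i',\eta).$$
All the projections on the right commute with $u$, so $Q_e(\pi(u)\eta)=Q_e(\eta)$ by \eqref{eq: covariance}.

Any other partition of $1-e$ into $e$-small projections can be conjugated by $G_{1-e}$ so as to commute with $(p_i)$. Invariance, \eqref{eq: covariance} and additivity over the common refinement show that it defines the same energy.

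Finally, compute $Q_{e'}(\eta)$ with a partition refining $(1-e,e-e')$. The parts below $e-e'$ contribute zero because $\eta$ is fixed by $G_e$. The other parts add up to $Q_e(\eta)$.
\end{proof}

\begin{lem}\label{lem: finite energy}
If some nonzero $\zeta\in\cH^e$ has finite energy, then $\pi$ has a nonzero subrepresentation of finite degree.
\end{lem}
\begin{proof}
Choose an integer $D\geq1$ with $Q_e(\zeta)/D<\norm\zeta^2$. Choose nonzero projections $e_j\leq e$ decreasing to $0$, and a maximal abelian subalgebra $A$ containing them.

The energy $Q_{e_j}$ is a closed quadratic form on $\cH^{e_j}$. On the closure of its domain, it is the form of a positive self-adjoint operator. This operator commutes with $G_{1-e_j}$ by Lemma \ref{lem: invariant}. Let $\mathcal E_j$ be its spectral subspace for $[0,D]$. Then $\mathcal E_j$ is $G_{1-e_j}$-invariant and
$$\operatorname{dist}(\zeta,\mathcal E_j)^2\leq Q_{e_j}(\zeta)/D=Q_e(\zeta)/D.$$
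If a unit vector $\eta\in\mathcal E_j$ has weight $\nu$ for a partition of $1-e_j$ into $e_j$-small projections, then $|\nu|\leq Q_{e_j}(\eta)\leq D$ by Lemma \ref{lem: additive}(ii). Every partition has a refinement of this kind, so $\mathcal E_j$ has degree at most $D$ as a representation of $G_{1-e_j}$.

Let $Z_j$ be the projection onto the largest $G_{1-e_j}$-subrepresentation of $\cH$ of degree at most $D$. These projections decrease, and $\norm{\zeta-Z_j\zeta}^2\leq Q_e(\zeta)/D$. So their limit $Z$ is nonzero, and it commutes with every $G_{1-e_j}$.

Let $u\in G$. The partial isometry $e_ju^*$ extends to a unitary $v_j$ supported under $e_j\vee ue_ju^*$. Then $v_ju\in G_{1-e_j}$ and $\rk v_j\leq2\tau(e_j)$. By (T1), $Z$ commutes with $\pi(u)$.

It remains to bound the degree of $Z\cH$, for which it suffices to consider partitions $(p_a)$ in $A$. By (T1), $\pi(\sum z_ap_a)$ is the strong limit of $\pi(e_j+\sum z_ap_a(1-e_j))$. So its Fourier coefficients of length greater than $D$ vanish on $Z\cH$, by dominated convergence.
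\end{proof}

To produce a vector of finite energy we use a smoothing estimate in $\U(5)$. We recall some classical facts on spherical harmonics \cite[Chapter 12]{Rud}, which also follow from the branching rule and Weyl's dimension formula. Let $K\cong\U(4)$ be the stabilizer of the first basis vector. The irreducible representations of $\U(5)$ with a nonzero $K$-fixed vector are the representations $E_{r,s}\subseteq(\C^5)^{\otimes r}\otimes(\overline{\C^5})^{\otimes s}$ of highest weight $(r,0,0,0,-s)$. The fixed vector is unique up to a scalar, and
$$\dim E_{r,s}=\frac{r+s+4}4\binom{r+3}3\binom{s+3}3\geq c\,(1+r+s)^4$$
for an absolute constant $c>0$.

\begin{lem}\label{lem: smoothing}
If $\cH^e\neq0$ for some projection $e$ with $\tau(e)\geq4/5$, then $\pi$ has a nonzero subrepresentation of finite degree.
\end{lem}
\begin{proof}
We may assume that $M=M_5(\C)\otimes N$ and $e=1-e_{11}$. Let $0\neq\xi\in\cH^e$. Let $K'\cong\U(4)$ be the subgroup of $\U(5)$ acting on the first four coordinates. Choose an irreducible representation $\sigma$ of $K'$ whose isotypic projection $P$ satisfies $\zeta:=P\xi\neq0$. Since $K'$ commutes with $G_{e_{55}}$, we have $\zeta\in\cH^{e_{55}}$. By Lemma \ref{lem: finite energy}, it suffices to show that $Q_{e_{55}}(\zeta)<\infty$.

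Let $v\in E_{r,s}$ be a $K$-fixed unit vector. The coefficient $\langle gv,v\rangle$ is $K$-bi-invariant, so it equals $\phi(g_{11})$ for a function $\phi$ on the unit disc. The law of $g_{11}$ has density proportional to $(1-|z|^2)^3$ under the Haar measure of $\U(5)$, and to $(1-|z|^2)^2$ under that of $K'$. Below, $dA$ is the area measure on the disc and the constants depend only on $\sigma$. The Cauchy--Schwarz inequality and Schur orthogonality give
\begin{align*}
\norm{Pv}^2&\leq(\dim\sigma)^2\int_{K'}|\phi(g_{11})|\,dg=C_1\int|\phi(z)|\,(1-|z|^2)^2\,dA\\
&\leq C_2\Big(\int|\phi(z)|^2(1-|z|^2)^3\,dA\Big)^{1/2}=\frac{C_3}{(\dim E_{r,s})^{1/2}}\leq\frac{C_4}{(1+r+s)^2}.
\end{align*}

As $\xi$ is $K$-fixed, its $\U(5)$-isotypic components $\xi_{r,s}$ have the form $v\otimes\kappa$, with $\kappa$ in a multiplicity space. The components of $\zeta$ are the vectors $P\xi_{r,s}$, and $d\pi(e_{ab})$ has norm at most $r+s$ on $E_{r,s}$. Hence for all $a,b$,
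$$\norm{d\pi(e_{ab})\zeta}^2\leq\sum_{r,s}(r+s)^2\norm{P\xi_{r,s}}^2\leq C_4\norm\xi^2.$$
Computing the energy with the partition $(e_{11},\dots,e_{44})$, we see that it is finite.
\end{proof}

\begin{thm}\label{thm: main}
Every tame representation of $G$ is equivalent to $\bigoplus_{k,l\geq0}\pi_{\cM_{k,l}}$, where the $(k,l)$-modules $\cM_{k,l}$ are unique up to isomorphism. In particular, a representation is tame if and only if it is continuous.
\end{thm}
\begin{proof}
We first show that a nonzero tame representation has a nonzero subrepresentation of finite degree. Fix a unit vector $\xi$. By (T1), there is a nonzero projection $e$ such that $G_e$ moves $\xi$ by at most $1/2$. The element of minimal norm in the closed convex hull of $\pi(G_e)\xi$ is then a nonzero vector of $\cH^e$.

Suppose that $\tau(e)<4/5$, and choose $p\geq e$ with $\tau(p)=\frac54\tau(e)$. By Lemma \ref{lem: smoothing} applied to $pMp$, the restriction of $\pi$ to $G_p$ has a nonzero subrepresentation of finite degree, and hence a nonzero pure one. Apply parts (i) and (iii) of Lemma \ref{lem: weight space} to it, with $n$ large. This gives a projection $e'\leq p$ with $\cH^{e'}\neq0$ and $\tau(e')\geq\frac65\tau(e)$. After finitely many such steps we reach a projection of trace at least $4/5$, and Lemma \ref{lem: smoothing} applies to $M$ itself.

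Now let $\pi$ be any tame representation. The orthogonal complement of $\bigcup_D\cH_{\leq D}$ is tame and has no nonzero subrepresentation of finite degree, so it is zero. Thus $\pi$ is in a unique way a direct sum of pure representations, one of each type, and Theorem \ref{thm: pure} finishes the proof.
\end{proof}

Theorem \ref{thm: intro classification} follows, the assertion on irreducibility being part of Theorem \ref{thm: pure}. Note that every irreducible continuous representation of $\U(M)$ is norm continuous, since it has finite degree.

\begin{cor}\label{cor: AC}
Every representation of $\U(M)$ on a separable Hilbert space is continuous. If $M$ does not have separable predual, then every such representation is trivial.
\end{cor}
\begin{proof}
The first assertion follows from Theorems \ref{thm: tame} and \ref{thm: main}. A nontrivial representation has a nonzero pure component with $k+l>0$. Its weight space $\cH_\mu$ is a nonzero separable Hilbert space carrying a normal representation or antirepresentation of the factor $N$, which is necessarily faithful. So $N$ has separable predual, and so does $M=M_n(\C)\otimes N$.
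\end{proof}

Theorem \ref{thm: intro classification} turns questions on the unitary dual of $\U(M)$ into questions on modules over $M$. The following one requires estimates that are uniform in $(k,l)$, which our arguments do not provide.

\begin{qu}
Let $M$ be a II$_1$ factor with property (T). Does the topological group $\U(M)$ have Kazhdan's property (T)?
\end{qu}

\end{document}
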